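\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\rc}{{\rm rc}}
\newcommand{\vir}{{\rm vir}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ev}{ev}

\title[The rational curve semifan]{Compactifications of moduli of polarized\\ K3 surfaces: the rational curve semifan}
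\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a combinatorial description, in every degree, of the semifan of the stable pair compactification of the moduli space of polarized K3 surfaces for the rational curve divisor. This answers a question of Alexeev and Engel.

The main step is a correspondence theorem for Type III degenerations. It determines the limits of the rational curves in the primitive class from weighted trees on an integral-affine sphere with 24 singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stable pair compactification of the moduli space of principally polarized abelian varieties has two remarkable features \cite{Ale02}. Its normalization is toroidal, and its fan is read off from a combinatorial object: a quadratic form determines a real torus with a tropical theta divisor, and the cones of the second Voronoi fan record the shape of that divisor. For polarized K3 surfaces of arbitrary degree, Alexeev and Engel \cite{AE23} established an analogue of the first feature and asked for the second. This paper supplies it.

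Let $F_{2d}$ be the moduli space of K3 surfaces with a primitive polarization $L$ of degree $2d$. On a general such surface, $|L|$ contains exactly $n_d$ rational curves, all nodal \cite{Bea99,Che02}, where
$$\sum_{d\ge -1} n_d\,q^{d+1}=\prod_{k\ge1}(1-q^k)^{-24}.$$
Their sum $R$ is the \emph{rational curve divisor}, proposed as a polarizing divisor by Keel. The stable pairs $(X,\epsilon R)$ and their limits form a compactification $\overline F{}^\rc_{2d}$.

For elliptic K3 surfaces, Alexeev, Brunyate and Engel \cite{ABE22} proved that the corresponding compactification has toroidal normalization, and they found its fan by drawing the limit of $R$ on an integral-affine sphere. For $F_{2d}$ itself, Alexeev and Engel \cite{AE23} proved that the normalization of $\overline F{}^\rc_{2d}$ is the semitoroidal compactification for some semifan $\mathfrak F^\rc$. Their proof does not identify it. They point out that the tropical counterpart of the pair $(X,R)$ is unknown, and pose its description, and with it that of $\mathfrak F^\rc$, as an open question.

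Let $X\to (C,0)$ be a Type III Kulikov model of a degeneration in $F_{2d}$. Its monodromy invariant $\lambda$ lies in a lattice $H\simeq I\!I_{2,18}$. We may arrange that the dual complex $B$ of $X_0$ is an integral-affine sphere with 24 distinct singularities, called \emph{nodes}. A curve on the generic fiber has a tropicalization, which is a weighted graph in $B$.

A \emph{tropical rational curve} is a balanced map $h$ from a weighted tree to $B$ which sends the leaves to nodes. We give it the multiplicity
\begin{equation}\label{eq:mult}
m(h)=\frac{\varepsilon(h)}{|\Aut h|}\ \prod_{\text{leaves}}\frac{(-1)^{w-1}}{w^2}\prod_{\text{other vertices}}\mu(v).
\end{equation}
Here $w$ is the weight at a leaf and $\mu(v)$ is a count of plane tropical curves, equal to Mikhalkin's multiplicity at a trivalent vertex. The factor $\varepsilon(h)\in\{0,1,2\}$ equals $1$ unless all weights have a common divisor. Precise definitions are in Section~\ref{sec:trop}. For a weighted graph $Z$, let $m(Z)$ be the sum of $m(h)$ over the finitely many $h$ of class $L$ with image $Z$.

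\begin{theorem}\label{intro1}
Suppose that the generic fiber of $X$ is general in $F_{2d}$. After a small slide of the nodes, for every $Z$ the number of rational curves in $|L|$ with tropicalization $Z$ is $m(Z)$. In particular,
$$\trop(R)=\sum_Z m(Z)\,Z\qquad\text{and}\qquad \sum_Z m(Z)=n_d .$$
\end{theorem}

We prove more in Theorem~\ref{thm:corr}: the points in which the limit of $R$ meets the double curves of $X_0$ are given, with multiplicities, by explicit binomial equations.

Now take the period of $X_0$ to be very general, and keep sliding nodes as long as $R$ is negative on some $(-1)$-curve. This stops at a divisor model $(X_0,R_0)$, whose numerical data are known from Theorem~\ref{intro1}. Let $\Lambda(R)\subset H$ be the lattice of classes of those integral-affine divisors which have degree zero on every curve disjoint from $R_0$. These divisors are supported on the graph $\trop(R)$, and the remaining conditions on them are listed in Lemma~\ref{lem:kinds}.

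\begin{theorem}\label{intro2}
Let $\lambda$ be a Type III monodromy invariant at any $0$-cusp of $F_{2d}$, and let $\sigma$ be the cone of $\mathfrak F^\rc$ containing $\lambda$ in its relative interior. Then
$$\operatorname{span}\sigma=\Lambda(R)^\perp\subset H\otimes\R.$$
Two such invariants lie in the relative interior of the same cone if and only if $\Lambda(R)\otimes\Q$ is the same at all rational points of the segment joining them.
\end{theorem}

Thus $\lambda$ is interior to a maximal cone exactly when $\Lambda(R)$ has rank one. It is interior to a wall exactly when the rank is two, and then $\Lambda(R)$ contains the equation of the wall. As with the second Voronoi fan, this is a rule which determines the cones from a tropical object. We do not enumerate the orbits of cones.

Explicit semifans were previously known for elliptic K3 surfaces \cite{ABE22}, and for the fixed curve of an involution \cite{AET23,AE22}. In these cases the polarizing divisor can be followed through a degeneration by hand. Compactifications suggested by mirror symmetry have been studied in degree two in \cite{HLL20}.

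Correspondence theorems go back to Mikhalkin \cite{Mik05} and Nishinou--Siebert \cite{NS06} for toric varieties, and to Gross--Pandharipande--Siebert \cite{GPS10} for log Calabi--Yau surfaces. The local factors in \eqref{eq:mult} are those of \cite{GPS10}. For K3 surfaces, Nishinou \cite{Nis15} constructed rational curves by degeneration, and Lin \cite{Lin21} matched counts of holomorphic and tropical discs on elliptic K3 surfaces. Theorem~\ref{intro1} concerns closed algebraic curves, and locates all of them.

The proof passes from the reduced Gromov--Witten theory of the degeneration to the ordinary theory of a threefold, an idea familiar for smooth surfaces \cite{BL00,MP13,KT14}. Our threefold is obtained by regluing the components of $X_0$. The curves miss the triple points, so the degeneration formula for a smooth divisor \cite{Li02,KLR23} applies, and it reduces the count to a system of binomial equations on a tree. Theorem~\ref{intro2} then follows by cutting the limits of rational curves into halves, which convert the moduli of a stable pair into periods of $X_0$.

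Section~\ref{sec:basics} collects background. Section~\ref{sec:trop} defines tropical rational curves and states the correspondence theorem, which is proved in Section~\ref{sec:limits}. Theorem~\ref{intro2} is proved in Section~\ref{sec:comp}. The ground field is $\C$.

\section{Basic notions}\label{sec:basics}

\subsection{Kulikov models and their periods}

The references for this subsection are \cite{FS86} and \cite[Secs.~3--4]{AE23}.

A \emph{Kulikov model} $X\to(C,0)$ is a proper family of K3 surfaces over a pointed smooth curve, where $X$ is a smooth algebraic space, $K_X\sim_C0$, and $X_0=\bigcup V_i$ is reduced with simple normal crossings. All our models are of Type III, meaning that $X_0$ has triple points. Put $D_{ij}=V_i\cap V_j$ and $D_i=\sum_jD_{ij}$. Then $V_i$ is a rational surface and $D_i$ is an anticanonical cycle. An \emph{exceptional curve} on $V_i$ is a $(-1)$-curve not contained in $D_i$.

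The logarithm of monodromy is $x\mapsto(x\cdot\lambda)\delta-(x\cdot\delta)\lambda$, with $\delta\in H^2(X_t,\Z)$ primitive isotropic. The \emph{monodromy invariant} $\lambda$ lies in $H=\delta^\perp/\delta\simeq I\!I_{2,18}$, and $\lambda^2>0$. The lattice of \emph{numerically Cartier classes} is
$$\widetilde\Lambda=\Big\{(\alpha_i)\in\bigoplus\Pic V_i\ \Big|\ \alpha_i\cdot D_{ij}=\alpha_j\cdot D_{ij}\Big\}.$$
Its quotient by the classes of the bundles $\cO_X(V_i)|_{X_0}$ is $\Lambda=\lambda^\perp\subset H$.

Orient the dual complex $B$, which is a sphere. This identifies $\Pic^0D_i$ with $\C^*$. It also makes the complement $D_{ij}^\circ\subset D_{ij}$ of the triple points a $\C^*$-torsor, with opposite actions coming from $V_i$ and $V_j$. For $\alpha\in\widetilde\Lambda$, choose $0$-cycles $P_{ij}=P_{ji}$ on $D_{ij}^\circ$ of degree $\alpha\cdot D_{ij}$. The \emph{period} of $X_0$ is
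\begin{equation}\label{eq:period}
\psi(\alpha)=\prod_i\Big[\alpha_i|_{D_i}\otimes\cO_{D_i}\big(-\textstyle\sum_jP_{ij}\big)\Big]\in\C^*.
\end{equation}
It is independent of the $P_{ij}$, and $\Pic X_0=\ker\psi$. The $d$-semistability of $X_0$ is the condition that $\psi$ descends to $\Lambda$. If $\alpha$ is represented by divisors $A_i\subset V_i$ missing the triple points, then
\begin{equation}\label{eq:ratios}
\psi(\alpha)=\prod_{i<j}\big[(A_i-A_j)|_{D_{ij}}\big].
\end{equation}
Each factor is a product of ratios of points of the torsor $D_{ij}^\circ$.

Suppose that the generic fiber has a primitive polarization $L$. Extend it to $X$ and write $L$ also for its class in $\Lambda$. This class need not be primitive.

\begin{lemma}\label{lem:order}
If $L$ is divisible by $g$ in $\Lambda$, then $\psi(L/g)$ has order exactly $g$.
\end{lemma}

\begin{proof}
We have $\psi(L)=1$, so it suffices to exclude $\psi(L/k)=1$ for $k>1$. In that case $L/k$ is the class of a line bundle $M$ on $X_0$, and $M^k\simeq L(\sum a_iV_i)|_{X_0}$ for some integers $a_i$. A neighborhood of $X_0$ retracts onto $X_0$. Hence $c_1(L)$ is divisible by $k$ on a nearby fiber, a contradiction.
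\end{proof}

We denote by $T\subset\Hom(\Lambda,\C^*)$ the connected component of $\{\psi'(L)=1\}$ containing $\psi$. It is a translate of an $18$-dimensional torus.

\subsection{The rational curve divisor and its semifan}

We call a polarized Kulikov model \emph{general} if, on its geometric generic fiber, all curves in $|L|$ are integral and the rational ones are nodal. This holds on a dense open subset of $F_{2d}$ \cite{Che02}. On a general model, let $R$ be the closure of the rational curve divisor, and put $R_0=R|_{X_0}$ and $R_i=R|_{V_i}$.

The model is a \emph{divisor model} if $R$ is relatively nef and contains no stratum of $X_0$. Then high multiples of $R$ contract $(X_0,\epsilon R_0)$ to the stable limit $(\overline X_0,\epsilon\overline R_0)$.

At the cusp $\delta$, a semifan is a locally rational polyhedral decomposition of the rational closure of the positive cone in $L^\perp\subset H\otimes\R$. It is determined by its Type III cones, those containing vectors of positive square. For such a cone $\sigma$, let $\sigma^\perp$ be its orthogonal complement in $H$. We use the following results.

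\begin{theorem}[\cite{AE23}]\label{thm:AE}
The normalization of $\overline F{}^\rc_{2d}$ is the semitoroidal compactification for a semifan $\mathfrak F^\rc$. Let $X$ be a general Kulikov model with monodromy invariant $\lambda$ and period $\psi$.
\begin{enumerate}
\item The equisingular $d$-semistable deformations of $(X_0,L)$ are parameterized by a neighborhood $U$ of $\psi$ in $T$. Each is the central fiber of a general Kulikov model with invariant $\lambda$. The divisor $R_0$ is independent of the smoothing and forms a flat family over $U$.
\item Let $\lambda$ be in the relative interior of $\sigma\in\mathfrak F^\rc$. The fibers of the holomorphic map $U\to\overline F{}^\rc_{2d}$ given by the stable limit have the same connected components as the fibers of $\psi'\mapsto\psi'|_{\sigma^\perp}$.
\end{enumerate}
\end{theorem}

Part (1) is the recognizability of $R$. Part (2) expresses that the stratum of $\sigma$ is, up to finite maps, the quotient of $T$ by the subtorus spanned by $\sigma$, and that a degeneration tends to the image of its period.

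\section{Tropical rational curves on integral-affine spheres}\label{sec:trop}

\subsection{Generic spheres and tropicalization}

The dual complex $B$ is an integral-affine sphere triangulated into unimodular triangles; see \cite[Sec.~5]{ABE22}. Toric components correspond to nonsingular vertices. We call $B$, and $X$, \emph{generic} if there are $24$ singularities of type $I_1$, the nodes. Every Kulikov model becomes generic after a base change and flops \cite{EF21}.

A \emph{refinement} of $X$ is a base change of some order $k$ followed by a crepant toroidal resolution. It subdivides the triangulation using the $\frac1k$-integral points of $B$. It multiplies $\lambda$ by $k$ and does not change $\Lambda$ or $\psi$. Any finite graph of rational segments lies in the $1$-skeleton of a refinement.

Two monodromy-invariant rays issue from each node. We always assume that both are directions of edges. The component $V$ at a node is then ruled, with two sections $D_\pm$ in its boundary, and the rest of the boundary forms two fibers. There is exactly one other reducible fiber $E_++E_-$, where $E_\pm$ is an exceptional curve meeting $D_\pm$. Flopping $E_\pm$ \emph{slides} the node along the corresponding edge.

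On a generic model, a class in $\Pic V_i$ is determined by its degrees on the $D_{ij}$. So an element of $\widetilde\Lambda$ is a weighted graph in the $1$-skeleton. We call it an \emph{integral-affine divisor}, and identify it with its pullbacks to refinements. It has a class in $\Lambda$.

Let $Q$ be a curve on the geometric generic fiber. Near a triple point $xyz=t$, the Newton polyhedron of a local equation of $Q$ defines a piecewise linear function on the corresponding triangle. The closure of $Q$ misses the triple point exactly when this function is linear. So, on some refinement, the limit of $Q$ misses all triple points. Its class in $\widetilde\Lambda$ is the \emph{tropicalization} $\trop(Q)$. The limit misses the triple points on every refinement whose $1$-skeleton contains $\trop(Q)$.

\begin{definition}
An integral-affine divisor is \emph{regular} if, near each node, it is supported on the two invariant rays. A general generic model is \emph{regular} if all $n_d$ rational curves have regular tropicalizations.
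\end{definition}

\begin{lemma}\label{lem:slide}
A general generic model becomes regular after a refinement and an arbitrarily small slide of each node.
\end{lemma}

\begin{proof}
Refine so that the $n_d$ tropicalizations lie in the $1$-skeleton. Take the standard subdivision of order $k\ge3$ and flop $E_+$ at each node. The node moves to an interior point of an old edge, in the direction of that edge. The flop is an isomorphism near the triple points, and changes only the weight of the short edge that the node traverses.
\end{proof}

\begin{remark}\label{rem:spheres}
The sphere attached to $\lambda$ can be written down explicitly. The group $O(H)$ is transitive on primitive vectors of a given positive square, so an isometry takes $\lambda$ into $I\!I_{1,17}\subset H$. For a multiple of any such vector, \cite[Sec.~7]{ABE22} builds a sphere from a lattice polygon, factors its singularities into nodes, and identifies $H$ with a lattice of tropical cycles. The isometry turns $L$ into a class of integral-affine divisors on this sphere. Regluing the Kulikov surface so that its period lies in $T$ gives the required degeneration \cite{FS86}.
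\end{remark}

\subsection{Tropical curves and their multiplicities}

\begin{definition}\label{def:curve}
A \emph{tropical rational curve} on a generic sphere $B$ is a finite tree $\Gamma$ without bivalent vertices, with positive integer weights $w_e$ on its edges, together with a map $h\colon\Gamma\to B$ such that:
\begin{enumerate}
\item Each edge maps to a straight path of positive length and rational slope, with rational endpoints. It reaches a node only along an invariant ray, and may continue along the opposite one.
\item Each leaf maps to a node.
\item Every other vertex $v$ maps to a nonsingular point. The outgoing primitive vectors at $v$, multiplied by the weights, sum to zero and span the plane.
\end{enumerate}
Curves are taken up to isomorphism and reparameterization of edges.
\end{definition}

The image of $h$, with weights added where edges overlap, is a regular integral-affine divisor $Z(h)$. The \emph{class} of $h$ is the class of $Z(h)$ in $\Lambda$. Only finitely many $h$ have a given image.

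\begin{definition}
For a leaf $v$ of weight $w$, put $\mu(v)=(-1)^{w-1}/w^2$.

For any other vertex $v$, let $m_1,\dots,m_n$ be the weighted outgoing vectors. Choose general lines $\ell_i\subset\R^2$ parallel to $m_i$, for $i<n$. Consider the trivalent plane tropical trees with labeled ends of weighted directions $m_1,\dots,m_n$, whose $i$th end lies on $\ell_i$ for $i<n$. Count each with the product over its vertices of $|\det(m,m')|$, where $m,m'$ are two of the three weighted vectors at the vertex. The total is $\mu(v)$.
\end{definition}

The number $\mu(v)$ does not depend on the lines. By \cite[Thm.~3.4]{GPS10}, it has the following meaning. In a toric surface whose fan contains the rays of the $m_i$, consider maps from $\bP^1$ meeting the boundary at $n$ marked points with contact vectors $m_i$. Fix general images on the boundary for the first $n-1$ marked points. Then
\begin{equation}\label{eq:GPS}
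\#\{\text{such maps}\}=\frac{\mu(v)}{w_1\cdots w_{n-1}}.
\end{equation}

\begin{definition}
Let $g(h)$ be the greatest common divisor of the weights of $h$, and let $w(h)$ be the sum of the weights at the leaves. Put
$$\varepsilon(h)=\begin{cases}1&\text{if }g(h)=1,\\ 2&\text{if }g(h)=2\text{ and }w(h)\equiv2\bmod4,\\ 0&\text{otherwise,}\end{cases}
\qquad m(h)=\frac{\varepsilon(h)}{|\Aut h|}\prod_v\mu(v).$$
For $Z$ of class $L$, put $m(Z)=\sum_{Z(h)=Z}m(h)$.
\end{definition}

If $L$ is primitive in $H$, then $\varepsilon(h)=1$ for all $h$ of class $L$. The next two examples are checks on the definition and are not used later.

\begin{example}
On the spheres of \cite{ABE22}, an interior node lies on a closed vertical invariant line, which crosses the horizontal section at a point $x$. Attach to the section at $x$ legs which start at the node and wind around this circle, with equal total weights in the two directions. Then $\mu(x)$ is the product of the weights of the legs, so a leg of weight $w$ contributes $(-1)^{w-1}/w$. If $q$ records the multiplicity of the circle, the sum over all such configurations is the constant term in $z$ of
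$$\prod_{a\ge0}(1+zq^{a+1/2})(1+z^{-1}q^{a+1/2}).$$
By the Jacobi triple product, this is $\prod_{k\ge1}(1-q^k)^{-1}$. It agrees with the contribution of a nodal fiber found by Bryan and Leung \cite{BL00}.
\end{example}

\begin{example}
Slide a node across an edge of weight $2$ whose primitive direction forms a lattice basis with the invariant direction. The curve acquires either one leg of weight $2$, with factor $4\cdot(-\frac14)=-1$, or two legs of weight $1$, with factor $\frac{2\cdot2}{2}=2$. If $g(h)=1$, the total factor is $1$. If $g(h)=2$, the first option changes $w(h)$ modulo $4$ and the second makes the weights coprime. The total is $0+2$ when $\varepsilon(h)=2$, and $-2+2$ when $\varepsilon(h)=0$. In each case the multiplicity is preserved.
\end{example}

\subsection{Positions on the double curves}

A triangulation is \emph{adapted} to $Z$ if the support of $Z$ is a bipartite subgraph of the $1$-skeleton. The order $2$ subdivision of any triangulation containing $Z$ is adapted.

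Suppose that the triangulation is adapted to $Z(h)$. Subdivide $\Gamma$ at the preimages of the vertices of $B$, and put $\mu(v)=1$ at the new bivalent vertices. Each vertex $v$ now determines a component $(V_v,D_v)$, and each edge $e$ determines an open double curve $G_e=D_{ij}^\circ$.

Let $g_v$ be the greatest common divisor of the weights at $v$. Let $\beta_v\in\Pic V_v$ be the class whose degree on a boundary component is the sum of $w_e/g_v$ over the edges at $v$ in that direction. For $p=(p_e)\in\prod_eG_e$ put
$$u_v(p)=\Big[\beta_v|_{D_v}\otimes\cO_{D_v}\Big(-\sum_{e\ni v}\frac{w_e}{g_v}p_e\Big)\Big]\in\Pic^0D_v=\C^*.$$

\begin{definition}
A \emph{position} of $h$ is a point $p\in\prod_eG_e$ such that
\begin{equation}\label{eq:pos}
u_v(p)=\eta_v\quad\text{for all }v,\qquad
\eta_v=\begin{cases}1&\text{if $v$ is a leaf,}\\(-1)^{(g_v-1)\sum_{e\ni v}w_e/g_v}&\text{otherwise.}\end{cases}
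\end{equation}
The set of positions is denoted $\Pos(h)$.
\end{definition}

These equations are binomial. At a leaf, $p_e$ is the point where $E_\pm$ meets the boundary. At a bivalent vertex, the two points lie in one fiber of the ruling. At a toric vertex the equation is
\begin{equation}\label{eq:toric}
\prod_{e\ni v}\big(-z_e(p_e)\big)^{w_e/g_v}=\eta_v ,
\end{equation}
where $z_e$ is the character $\det(m_e/w_e,\,\cdot\,)$. Indeed, the left side of \eqref{eq:toric} is a constant multiple of $u_v^{\pm1}$. Both equal $1$ on the boundary points of a rational curve with contact vectors $m_e/g_v$, the former by Weil reciprocity.

\begin{lemma}\label{lem:pos}
A curve $h$ of class $L$ has a position if and only if $\varepsilon(h)\ne0$. In that case
$$|\Pos(h)|=g(h)\,\frac{\prod_ew_e}{\prod_vg_v}.$$
\end{lemma}

\begin{proof}
Write $g=g(h)$. The map $(u_v)$ is a translate of a homomorphism of tori. Its matrix has entries $\pm w_e/g_v$, with opposite signs at the two ends of $e$, and has one more row than columns. Delete the row of a vertex $v_0$, and match every other vertex with its edge leading toward $v_0$. The resulting matrix is triangular, with determinant $\pm g_{v_0}\prod w_e/\prod g_v$.

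So the kernel is finite. Its order is the greatest common divisor of these minors, which is the stated number. The image is the kernel of the primitive character with exponents $g_v/g$. By \eqref{eq:period},
\begin{equation}\label{eq:relation}
\prod_vu_v^{\,g_v/g}=\psi(L/g).
\end{equation}
Thus a position exists if and only if $\psi(L/g)=\prod_v\eta_v^{\,g_v/g}$.

If $g$ is odd, then at each vertex either $g_v$ is odd or all $w_e/g$ are even, so the right side is $1$. If $g$ is even, then all $g_v$ are even. Edges joining two non-leaves then contribute twice, and the right side is $(-1)^{w(h)/g}$. By Lemma~\ref{lem:order}, the left side has order $g$. Hence equality holds exactly when $g=1$, or when $g=2$ and $w(h)/2$ is odd.
\end{proof}

\begin{theorem}[Correspondence Theorem]\label{thm:corr}
Let $X$ be a general generic Kulikov model. Let $Z$ be a regular integral-affine divisor of class $L$ to which the triangulation is adapted, and let $P$ be a $0$-cycle on $\bigsqcup D_{ij}^\circ$. The number of rational curves in $|L|$ on the geometric generic fiber which have tropicalization $Z$, and whose limit cuts out $P$ on the double curves, is
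$$\sum_{Z(h)=Z}\ \ \sum_{\substack{p\in\Pos(h)\\ \sum w_ep_e=P}}\frac{m(h)}{|\Pos(h)|}.$$
\end{theorem}

Summing over $P$ and applying Lemmas~\ref{lem:slide} and~\ref{lem:pos} gives Theorem~\ref{intro1}. We also get the following.

\begin{corollary}\label{cor:stop}
Each $m(Z)$ is a nonnegative integer and $\sum_Zm(Z)\le n_d$. Equality holds if and only if the model is regular.
\end{corollary}

So regularity depends only on $B$ and the class $L$. On a regular sphere, one finds $\trop(R)$ by a finite search, which is complete once the multiplicities add up to $n_d$.

\section{Limits of rational curves}\label{sec:limits}

\subsection{Stable log maps which miss the triple points}

Give $X$ the divisorial log structure of $X_0$, and let $W\subset X$ be the complement of the triple points. Until Section~\ref{sec:vertex}, a \emph{log map} is a basic stable log map of genus zero without marked points \cite{GS13}. Log maps form an algebraic stack \cite{Wis16}, which is proper over the stack of the underlying stable maps \cite{ACMW17}.

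A log map $f\colon\Sigma\to W_0$ sends no component onto a double curve. So its image cycle $A=f_*\Sigma$ is a collection of divisors $A_i\subset V_i$. If the limit of a rational curve misses the triple points, then by stable reduction it is the image cycle of a log map. The first three lemmas do not require $X$ to be generic.

\begin{lemma}\label{lem:cartier}
Let $\mathcal X$ be a log smooth deformation of $X_0$ over a local Artinian $\C$-algebra, and let $f\colon\Sigma\to\mathcal X$ be a family of log maps missing the triple points. Then the image cycle of the closed fiber is the restriction of a Cartier divisor on $\mathcal X$.
\end{lemma}

\begin{proof}
Off the double curves, $\mathcal X$ is smooth over the base. There the complex $Rf_*\cO_\Sigma$ is perfect and generically exact, and its determinant defines a Cartier divisor.

Near a point of a double curve, write $\mathcal X$ analytically as the product of $N=\{xy=t\}$ and a disc with coordinate $z$. Let $\Sigma'$ be the preimage of this neighborhood. After shrinking, $\pi\colon\Sigma'\to N$ is proper, and it is finite and flat over the two punctured branches of $N$. Over these branches our divisor is defined by the characteristic polynomial of $f^*z$. So it suffices to show that $\operatorname{Tr}_\pi(a)$ extends to a function on $N$ for every $a\in\cO(\Sigma')$. The case $a=1$ says that the degrees over the two branches agree.

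A pair of Laurent series $\sum a_kx^k$ and $\sum b_ky^k$ comes from a function on $N$ if and only if $a_{-k}=t^kb_k$ and $b_{-k}=t^ka_k$ for all $k\ge0$. Equivalently, its product with each section $\theta$ of $\omega_N=\cO_N\,d\log x$ has total residue zero. Since $f$ is a log map, $\pi^*\theta$ is a section of the relative dualizing sheaf of $\Sigma'$. So the integral of $a\,\pi^*\theta$ over the boundary of $\Sigma'$ vanishes. This integral is the total residue of $\operatorname{Tr}_\pi(a)\,\theta$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $A$ be the image cycle of a log map to $W_0$, and let $p\in A\cap D_{ij}$. There are a divisor $0\le A'\le A$ and an integer $w>0$ with
$$A'_j|_{D_{ij}}-A'_i|_{D_{ij}}=w\,p,$$
such that on every other double curve the two restrictions of $A'$ agree.
\end{lemma}

\begin{proof}
Let $K$ be a connected component of the preimage of the double locus. It maps to a point. Apply the residue theorem to $f^*d\log x$ near $K$. It shows that the branches of $\Sigma$ leaving $K$ into the two adjacent components have equal total contact order with the double curve. This order is positive, since $f$ is not constant.

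Choose $K$ over $p$. As $\Sigma$ is a tree, each connected component of $\Sigma\setminus K$ is attached to $K$ by a single branch. Let $A'$ be the image cycle of the union of those components whose branch goes into $V_j$.
\end{proof}

We call $A'/w$ a \emph{half-curve} at $p$ on the side of $V_j$. The following rigidity argument is a form of the one used in \cite{AE23}.

\begin{lemma}\label{lem:rigid}
Let $(V,D)$ be an anticanonical pair and let $P$ be a finite set of smooth points of $D$. In a given class, only finitely many irreducible rational curves meet $D$ in a subset of $P$.
\end{lemma}

\begin{proof}
Otherwise there is a generically immersive map $F\colon\bP^1\times\Delta\to V$, with $\Delta$ a disc, such that $F^{-1}(D)$ is a union of disjoint sections, each contracted to a point of $P$. Let $\Omega$ be a $2$-form with divisor $-D$. Near a point of $P$, it is a unit times $d\log x\wedge dz$, with $z=0$ at the point.

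Near a contracted section $\{u=0\}$, the function $F^*x$ is a unit times a power of $u$, and $F^*z$ is divisible by $u$. So $F^*\Omega$ is holomorphic. Since $\bP^1\times\Delta$ has no nonzero holomorphic $2$-form, this is a contradiction.
\end{proof}

\begin{corollary}\label{cor:finite}
The log maps to $W_0$ whose image has a given class in $\widetilde\Lambda$ have only finitely many image cycles. The image cycle is locally constant in families of log maps to $W_0$.
\end{corollary}

\begin{proof}
The divisors $A'$ of Lemma~\ref{lem:half} have finitely many possible classes in $\bigoplus\Pic V_i$. If two of them, at points $p$ and $p'$, have the same class, then \eqref{eq:ratios} applied to their difference gives $(p/p')^w=1$. So all the image cycles meet the double locus in one finite set, and Lemma~\ref{lem:rigid} applies.

In a family of maps to $W_0$, no $A_i$ can acquire a double curve as a component. Hence the classes of the $A_i$ are locally constant, and the second statement follows.
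\end{proof}

\subsection{The reduced class}

From now on, $X$ and $Z$ are as in Theorem~\ref{thm:corr}.

Regluing each $D_{ij}$ by $c_{ij}\in\C^*$ multiplies $\psi(\alpha)$ by $\prod c_{ij}^{\,\alpha\cdot D_{ij}}$. A class $\alpha$ is determined by these exponents, so some multiple of any cocharacter of $\Hom(\Lambda,\C^*)$ is realized by regluing. Choose one which is nontrivial on $L$. We get an algebraic family $Y\to S$ of $d$-semistable surfaces with constant components. Here $S$ is an open subset of $\C^*$ with coordinate $1+s$, and $Y_0=X_0$.

Shrink $S$ so that $\psi_s(L)-1$ vanishes only at $s=0$, where its zero is simple. Shrink it further so that the log structure of $X_0$ extends to $Y$, which is possible by $d$-semistability \cite{KN94}. Then $Y$ is a log smooth threefold over the standard log point. Let $Y^\circ\subset Y$ be the complement of the triple locus.

A log map to $Y^\circ$ lands in a fiber $Y_s$. If its image has class $Z$, then $\psi_s(L)=1$ by Lemma~\ref{lem:cartier}, so $s=0$. By Corollary~\ref{cor:finite}, the log maps to $Y^\circ$ with a given image cycle $A$ of class $Z$ form an open and closed substack $\cM_A(Y^\circ)$.

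\begin{proposition}\label{prop:reduced}
The stack $\cM_A(Y^\circ)$ is proper. The degree of its virtual class is the number of rational curves in $|L|$ whose limit is $A$.
\end{proposition}

\begin{proof}
We work over $O=\C[[t]]$, the completed local ring of $C$ at $0$.

(1) \emph{The moduli stack over $O$.} In the stack of log maps to $W/O$, let $\cM_A$ be the set of maps whose image cycle equals $A$ or specializes to $A$. A map to the generic fiber whose image specializes to $A$ has class $L$. It is therefore the normalization of one of the $n_d$ nodal curves, and is an isolated reduced point of the generic fiber of the stack. Together with Corollary~\ref{cor:finite}, this shows that $\cM_A$ is stable under specialization and generization. So it is open and closed.

Its closed fiber is proper, because the ordinary stable maps with image cycle $A$ form a proper stack. Each of its finitely many generic points has a stable limit in $X$, and this limit lies in $W$ because its image is $A$. Thus $\cM_A$ is proper over $O$.

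(2) \emph{A first-order deformation.} Let $\Theta$ be the relative log tangent bundle of $X/O$. One has $H^2(X_0,\Theta)=0$ \cite{KN94}. Hence the Kodaira--Spencer class of $Y$ at $s=0$ lifts to a class $\kappa\in H^1(X,\Theta)$. It defines a log smooth deformation $X'$ of $X$ over $O[s]/(s^2)$, and an extension
$$0\to\Theta\to\mathcal F\to\cO_X\to0 .$$
The restriction of $\mathcal F$ to $X_0$ is that of the log tangent bundle of $Y$.

The bundle $\cO_{X_0}(A)$ extends to $X$, as a twist of $L$ by components of $X_0$. The obstruction to extending it further to $X'$ lies in $H^2(X,\cO_X)\simeq O$. It is a unit, because $\psi_s(L)\ne1$ modulo $s^2$.

We claim that a deformation of a point of $\cM_A$ as a log map to $X'$ factors through $X$. By properness, it suffices to check this at points of the closed fiber, over local Artinian $O[s]/(s^2)$-algebras. Over such an algebra, Lemma~\ref{lem:cartier} gives an extension of $\cO_{X_0}(A)$. Extensions are unique since $H^1(X_0,\cO)=0$, so modulo $s$ it is the extension coming from $X$. The obstruction to lifting the latter is a unit times $s$. Hence $s=0$ in the algebra, which proves the claim.

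The same argument applies to $Y$, where the existence of the line bundle forces $\psi_s(L)=1$ in the algebra. So $\cM_A(Y^\circ)$ is the closed fiber of $\cM_A$, as a stack.

(3) \emph{Obstruction theories.} Let $\pi$ be the universal curve over $\cM_A$ and $f$ the universal map. Given a square-zero extension of the source log curve with ideal $I$, the local extensions of $f$ as a map to $X'$ form a torsor under $f^*\mathcal F\otimes I$. By step (2), its global sections are exactly the extensions of $f$ as a map to $X$. By \cite[Thm.~4.5]{BF97}, the complex $(R\pi_*f^*\mathcal F)^\vee$ is therefore a perfect obstruction theory for $\cM_A$, relative to the stack of log curves over $O$. The virtual dimension over $O$ is $\chi(f^*\mathcal F)-3=0$.

On the closed fiber, this is the usual obstruction theory of log maps to $Y^\circ$. The generic fiber is reduced of dimension zero, so there the virtual class is the fundamental class. The virtual classes of the two fibers are Gysin pullbacks of one class on $\cM_A$, as in \cite[Thm.~A.3]{MR20}. Since $\cM_A$ is proper over $O$, they have the same degree.
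\end{proof}

\subsection{The degeneration formula}\label{sec:degen}

Remove from $Y^\circ$ the double surfaces on which $Z$ has weight zero, and the components which do not meet $Z$. Our maps avoid them. Since the triangulation is adapted, what remains is a union of two smooth threefolds along a smooth divisor, all possibly disconnected.

We use the cycle version of the degeneration formula \cite[Thm.~1.5]{KLR23}. In genus zero it says that
\begin{equation}\label{eq:KLR}
\deg\,[\cM]^\vir=\sum_\Gamma\frac{\prod_ew_e}{|\Aut\Gamma|}\,\deg\Delta^!\prod_v[\cM_v]^\vir .
\end{equation}
Here $\Gamma$ runs over trees in which each vertex carries a component and a curve class, and each edge carries a component of the double locus and a contact order $w_e>0$. The stack $\cM_v$ parameterizes genus zero stable log maps to the component of $v$, with one marked point of contact order $w_e$ for each edge at $v$. The map $\Delta$ is the product over the edges of the diagonals of the double locus.

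The formula comes from an equality of cycle classes. So it holds for any proper open and closed substack $\cM$ of the stack of log maps, if on the right we keep the part of the fiber product which glues to maps in $\cM$.

\begin{remark}
In \cite{KLR23} the target is projective and its two components and double locus are connected. The proof there decomposes the fundamental class of a stack of log curves, glues log structures locally at the nodes of the source, and compares obstruction theories by the normalization sequence. These steps use neither connectedness nor projectivity. Projectivity serves to make the moduli stacks proper, and we check properness directly in Proposition~\ref{prop:reduced} and Lemma~\ref{lem:vertex}. The formula is applied in the same way, to maps avoiding the deeper strata of a degeneration, in \cite[Sec.~5]{GPS10} and \cite[Secs.~6--7]{Bou19}.
\end{remark}

In our case the curve class at a vertex is determined by the contact orders. So the trees contributing in class $Z$ are weighted trees mapping simplicially to $B$ with image $Z$, and balanced at the nonsingular vertices. We define $g_v$ and $u_v$ for them as before. Since the components of $Y$ are products, $\cM_v=M_v\times S$ with the product virtual class. Here $M_v$ is the stack of stable log maps to $(V_v,D_v)$ with the given contact orders which miss the nodes of $D_v$. Its virtual dimension is $n-1$, where $n$ is the valence of $v$.

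\subsection{The contribution of a vertex}\label{sec:vertex}

Call a vertex \emph{admissible} if it is of one of three kinds: a leaf at a node; a bivalent vertex with opposite edges of equal weight; or a vertex at a nonsingular point whose edges span the plane. The trees with only admissible vertices are exactly the subdivided tropical rational curves.

\begin{lemma}\label{lem:vertex}
The evaluation map $\ev\colon M_v\to\prod_{e\ni v}G_e$ is proper, with image in the hypersurface $\{u_v^{g_v}=1\}$. As a cycle on this hypersurface,
$$\ev_*[M_v]^\vir=\frac{g_v\,\mu(v)}{\prod_{e\ni v}w_e}\,\big[\{u_v=\eta_v\}\big]$$
if $v$ is admissible, and $\ev_*[M_v]^\vir=0$ otherwise.
\end{lemma}

\begin{proof}
The image curve has class $g_v\beta_v$ and cuts out $\sum w_ep_e$ on $D_v$. This gives $u_v^{g_v}=1$.

(1) \emph{Properness.} The stack of stable log maps to the complete pair $(V_v,D_v)$ is proper. So we must show that such a map misses the nodes of $D_v$ whenever its marked points do.

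Suppose that $v$ is at a node of $B$. Since $Z$ is regular, the class is $aE_++bE_-$. The curve therefore lies in one fiber of the ruling, the fiber through its marked points. That fiber misses the nodes of $D_v$.

Suppose that $V_v$ is toric. The tropicalization of the map is a balanced tree in $\R^2$, whose ends lie on rays of the fan. By induction from the ends, balancing shows that every edge lies on a line through the origin. If the tree met an open two-dimensional cone, a connected piece of it in that cone would be bounded and lie on one ray. Balancing would fail where this piece is farthest from the origin. So the map misses the torus-fixed points.

(2) \emph{Edges spanning the plane.} By regularity, $V_v$ is toric. Its log tangent bundle is trivial, so $M_v$ is unobstructed and log smooth. The virtual class is the fundamental class, and the maps
$$\tau\mapsto c\prod_e(\tau-a_e)^{m_e},\qquad c\in(\C^*)^2,$$
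form a dense irreducible open subset.

Such a map is the composition of a map with contact vectors $m_e/g_v$ and the $g_v$th power map of the torus. The boundary points $p'_e$ of the first map satisfy $\prod(-z_e(p_e'))^{w_e/g_v}=1$, and $z_e(p_e)=z_e(p_e')^{g_v}$. This gives \eqref{eq:toric}. So $\ev$ maps to the irreducible hypersurface $\{u_v=\eta_v\}$. The projection of this hypersurface to the first $n-1$ factors has degree $w_n/g_v$. By \eqref{eq:GPS}, the degree of $\ev$ is $g_v\mu(v)/\prod w_e$.

(3) \emph{Parallel edges.} Now the curve lies in a fiber of a ruling, so the image of $\ev$ has dimension at most one. The pushforward therefore vanishes for $n\ge3$.

Let $n=2$. If $v$ is not admissible, then it is at a node and the class is $aE_++bE_-$ with $a\ne b$. The curve lies in the reducible fiber, the image of $\ev$ is a point, and the pushforward vanishes. If $v$ is admissible of weight $w$, the class is $w$ times a fiber. Over a general fiber there is one map, the cover of degree $w$ totally ramified at the two marked points. It is unobstructed and has $w$ automorphisms. So the coefficient is $1/w=g_v/w^2$.

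Let $n=1$. By balancing, $v$ is at a node, and the class is $wE_\pm$. The degree of the virtual class is $(-1)^{w-1}/w^2$, by \cite[Prop.~5.2]{GPS10} and the equality of relative and log invariants \cite{AMW14}. Since $g_v=w$, this is the stated coefficient.
\end{proof}

\subsection{Proof of the Correspondence Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Let $\cM$ be the union of the stacks $\cM_A(Y^\circ)$, over the finitely many $A$ of class $Z$ which cut out $P$. By Proposition~\ref{prop:reduced}, the number we want is $\deg[\cM]^\vir$. We compute it from \eqref{eq:KLR}, pushing forward along the proper evaluation maps.

Fix a tree $\Gamma$, and let $g$ be the greatest common divisor of its weights. The $S$-components of the diagonal conditions are transverse, and they identify all the parameters $s$. What remains is to intersect the hypersurfaces of Lemma~\ref{lem:vertex} in $S\times\prod_eG_e$. Consider the map
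$$(u_v)\colon\ S\times\prod_eG_e\longrightarrow\prod_v\C^*,$$
where $u_v$ is computed on $Y_s$. It is given by monomials, and its source and target have the same dimension. For fixed $s$ it has finite fibers, as in the proof of Lemma~\ref{lem:pos}. By \eqref{eq:relation}, the character with exponents $g_v/g$ pulls back to the nonconstant function $\psi_s(L/g)$. Hence the map is \'etale with finite fibers.

It follows that the intersection is finite and transverse. By Lemma~\ref{lem:vertex}, the tree contributes zero unless it comes from a tropical rational curve $h$. In that case the intersection is $\{0\}\times\Pos(h)$, and the part belonging to $\cM$ consists of the positions with $\sum w_ep_e=P$. Each of them contributes
$$\frac{\prod_ew_e}{|\Aut h|}\,\prod_v\frac{g_v\,\mu(v)}{\prod_{e\ni v}w_e}
=\frac{\prod_v\mu(v)}{|\Aut h|}\cdot\frac{\prod_vg_v}{\prod_ew_e}.$$
When a position exists, $\varepsilon(h)=g(h)$. So by Lemma~\ref{lem:pos} this equals $m(h)/|\Pos(h)|$.
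\end{proof}

\section{Compactification for the rational curve divisor}\label{sec:comp}

\subsection{Divisor models of degenerations}

Fix a Type III monodromy invariant $\lambda$. Replacing it by a multiple, choose a regular model whose triangulation is adapted to $\trop(R)$. By Theorem~\ref{thm:AE}(1) and Corollary~\ref{cor:stop}, we may take its period to be very general in $T$. In particular, $\psi(\alpha)$ is a root of unity only for $\alpha\in\Q L$.

The divisor $R_0$ misses the triple points. Theorem~\ref{thm:corr} gives its class $\sum m(Z)Z$, and also the $0$-cycle that it cuts out on the double curves:
\begin{equation}\label{eq:P}
P_R=\sum_{m(Z)>0}\ \sum_{Z(h)=Z}\ \sum_{p\in\Pos(h)}\frac{m(h)}{|\Pos(h)|}\sum_ew_e\,p_e .
\end{equation}

Suppose that an exceptional curve $E\subset V_i$ meets $D_{ij}$ at $p$ and has $R\cdot E=-k<0$. Its flop contracts $E$ in $V_i$ and blows up $p$ in $V_j$, with exceptional curve $E'$. On the sphere, one unit of charge slides along an edge. The divisor $R_i$ is pushed forward, $R_j$ is replaced by its pullback minus $kE'$, and $P_R$ is replaced by $P_R-kp$. The result is again a Kulikov model with the same $\Lambda$ and $\psi$, although it need not be generic.

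\begin{proposition}\label{prop:flops}
Every sequence of such flops is finite. A maximal one ends at a divisor model.
\end{proposition}

\begin{proof}
These are flops of a smooth threefold which are negative for the effective divisor $R$, so they terminate \cite{Kol89}. They are isomorphisms near the triple points, so $R$ continues to contain no stratum.

Let $N\subset V_i$ be an irreducible curve with $R\cdot N<0$. It is a component of $R_i$, so $N^2<0$ and $N\not\subset D_i$. By adjunction, $N$ is either an exceptional curve or a $(-2)$-curve disjoint from $D_i$. The latter would give a class in $\Lambda$ with square $-2$ and period $1$, which is impossible for very general $\psi$. So when no flop is available, $R$ is nef.
\end{proof}

From now on $(X_0,R_0)$ denotes this divisor model. As the proof shows, its components contain no $(-2)$-curves disjoint from the boundary. We continue to call the elements of $\widetilde\Lambda$ integral-affine divisors, as in \cite{ABE22}.

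\begin{definition}
The lattice $\Lambda(R)\subset\Lambda$ is the image of the set of $\alpha\in\widetilde\Lambda$ such that $\alpha\cdot N=0$ for every irreducible curve $N\subset X_0$ disjoint from $R_0$.
\end{definition}

It contains the class $n_dL$ of $R_0$. The next lemma lists the curves $N$.

\begin{lemma}\label{lem:kinds}
Each component $V_i$ is of one of three kinds.
\begin{enumerate}
\item \emph{Trivial:} $R_i=0$. Every curve in $V_i$ is disjoint from $R_0$.
\item \emph{Ruled:} $R_i\ne0$ and $R_i^2=0$. Then $R_i$ is supported on full fibers of a ruling. The curves disjoint from $R_0$ are the components of the other fibers.
\item \emph{Big:} $R_i^2>0$. The curves of degree zero are boundary components and finitely many pairwise disjoint exceptional curves.
\end{enumerate}
A boundary component is disjoint from $R_0$ if and only if it has degree zero. An exceptional curve is disjoint from $R_0$ if and only if it has degree zero and its boundary point is not in $P_R$.
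\end{lemma}

\begin{proof}
The divisor $R_0$ is connected, being a limit of connected curves, and $\sum R_i^2>0$. Suppose that $R_i\ne0$ and $R_i^2=0$. Then $R_i$ meets $D_i$, since otherwise it would be all of $R_0$. Thus $R_i\cdot K_{V_i}<0$, and Riemann--Roch gives $h^0(R_i)\ge2$. As $R_i$ is nef, its moving part $M$ satisfies $M^2=M\cdot R_i=0$. By the Hodge index theorem, $M$ is proportional to $R_i$. So $M$ defines a ruling, and $R_i$ is supported on full fibers by Zariski's lemma.

If $R_i^2>0$, the curves of degree zero span a negative definite lattice. By adjunction, those outside the boundary are exceptional curves. They are disjoint, since otherwise $(E+E')^2\ge0$ for two of them.

Finally, a curve of degree zero is either contained in $R_0$ or disjoint from it. This gives the last two statements.
\end{proof}

\begin{remark}
All of this is combinatorial. The exceptional curves on an anticanonical pair without interior $(-2)$-curves depend only on its deformation type \cite{GHK15,Fri15}. Their boundary points, and the points of \eqref{eq:P}, have coordinates which are roots of unity times monomials with rational exponents in the gluing parameters. For very general $\psi$, one decides whether two such points agree by comparing exponents and roots of unity.
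\end{remark}

\subsection{Stable models and the periods of their components}

For a big component $V_k$, let $V_k'$ be the contraction of the exceptional curves disjoint from $R_0$. Let $(\widehat V_k,\widehat D_k)$ be the anticanonical pair obtained from $V'_k$ by blowing up each point $p\in R_k\cap D_k$ once, with exceptional curve $E_p$. Its period is the restriction map
$$\varphi_k\colon\widehat D_k^\perp\to\Pic^0\widehat D_k=\C^*,$$
where $\widehat D_k^\perp$ is the lattice of classes orthogonal to all components of $\widehat D_k$.

Let $U$ be as in Theorem~\ref{thm:AE}. Since $\psi$ is very general, we may shrink $U$ so that the following deform over it with unchanged incidences: the flopped curves, the components of $R_0$, the points of $P_R$, the rulings with their reducible fibers, and the curves of degree zero on the big components. No new curves of degree zero appear on the big components, since only finitely many classes are possible. Thus $\psi(\alpha)$ and $\varphi_k(x)$ become invertible holomorphic functions on $U$.

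\begin{lemma}\label{lem:span}
In $\cO(U)^*\otimes\Q$, the functions $\psi(\alpha)$ for $\alpha\in\Lambda(R)$ span the same subspace as the functions $\varphi_k(x)$ for big $V_k$ and $x\in\widehat D_k^\perp$.
\end{lemma}

\begin{proof}
We use rational coefficients. An element of $\widehat D_k^\perp$ has the form $x=\xi-\sum a_pE_p$. Here $\xi\in\Pic V_k$ is orthogonal to the contracted curves, and $\xi\cdot D_{kj}=\sum_{p\in D_{kj}}a_p$. By Lemma~\ref{lem:kinds}, the classes $\xi$ which occur are exactly those orthogonal to all curves in $V_k$ disjoint from $R_0$.

Each point $p$ lies on the limit of a rational curve. By Lemma~\ref{lem:half}, there is a half-curve $A_p$ at $p$, supported on $R_0$, on the side opposite to $V_k$. Then
$$\alpha(x)=\xi+\sum_pa_pA_p$$
is numerically Cartier, and has degree zero on all curves disjoint from $R_0$. In \eqref{eq:period}, take the $0$-cycles to be the restrictions of $\sum a_pA_p$, using the side of $V_j$ on each $D_{kj}$. All factors but the $k$th are trivial, and we get $\psi(\alpha(x))=\varphi_k(x)$. This proves one inclusion.

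Conversely, let $\alpha=(\alpha_i)$ have degree zero on all curves disjoint from $R_0$. On a trivial component $\alpha_i=0$. On a ruled component, $\alpha_i$ is orthogonal to the fiber class and to the components of all fibers outside $R_i$. So it is a combination of components of $R_i$. For each big component, choose $x_k$ whose first term is $\xi=\alpha_k$. Then $\alpha-\sum_k\alpha(x_k)$ is represented by a divisor supported on $R_0$. By \eqref{eq:ratios}, its period is a product of powers of ratios $p/q$, where $p,q\in P_R$ lie on one double curve.

It remains to treat such a ratio. The horizontal boundary of a ruled component is either a bisection or two sections. In the second case, the ruling identifies the two sections, matching their triple points and their points of $P_R$. So it carries $p/q$, up to inversion, to a ratio on the next double curve.

Continuing in both directions, we must reach a big component. Otherwise the part of $R_0$ in the ruled components that we have visited would be a union of connected components of $R_0$, and $R_0$ would meet no big component. On the boundary of a big component $V_k$, the ratio is $\varphi_k(E_p-E_q)^{\pm1}$.
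\end{proof}

\begin{lemma}\label{lem:constant}
Let $U'\subset U$ be a connected complex submanifold. The stable limit is constant on $U'$ if and only if all the periods $\varphi_k$ are constant on $U'$.
\end{lemma}

\begin{proof}
A holomorphic map from $U'$ with countable image is constant. By the Torelli theorem for anticanonical pairs \cite{GHK15,Fri15}, members of a connected family with equal periods are isomorphic. So $\varphi_k$ is constant if and only if the pairs $(\widehat V_k,\widehat D_k)$ fall into countably many isomorphism classes. It therefore suffices to show that the stable pair and the collection of pairs $(\widehat V_k,\widehat D_k)$ determine each other up to countably many choices.

The normalization of $\overline X_0$ is the disjoint union, over the big components, of the images $\overline V_k$ of $V_k$ under high multiples of $R_k$. Write $\overline D_k$ and $\overline R_k$ for the images of the two divisors.

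Suppose that the stable pair is given. By Lemma~\ref{lem:kinds}, the map $V_k'\to\overline V_k$ contracts the boundary components of degree zero and some exceptional curves contained in $R_k$. These exceptional curves are disjoint from each other and from the contracted boundary. So $V_k'$ is obtained from the minimal resolution of $\overline V_k$ by blowing up nodes of the boundary and points of $\overline R_k\cap\overline D_k$. This leaves countably many choices. The divisor $R_k$ is the pullback of $\overline R_k$, and so each choice determines $\widehat V_k$.

Suppose that the pairs $(\widehat V_k,\widehat D_k)$ are given. There are countably many choices of the curves $E_p$, and hence of $V'_k$ with its marked points. The components of $R_k$ are rational curves meeting the boundary only at these points. By Lemma~\ref{lem:rigid}, there are countably many choices for $R_k$. Finally, a stable pair is determined by its normalization and an involution of the normalized conductor preserving the different \cite[Ch.~5]{Kol13}. The conductor with its different has ample log canonical class, so there are only finitely many such involutions.
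\end{proof}

\subsection{Proof of main theorem}

\begin{proof}[Proof of Theorem~\ref{intro2}]
Both $\sigma^\perp$ and $\Lambda(R)$ are sublattices of $\Lambda$ containing a multiple of $L$. Let $U'\subset U$ be a connected submanifold. By Theorem~\ref{thm:AE}(2), Lemma~\ref{lem:constant} and Lemma~\ref{lem:span}, in that order, the following conditions on $U'$ are equivalent:
\begin{enumerate}
\item the restriction of the period to $\sigma^\perp$ is constant;
\item the stable limit is constant;
\item all the $\varphi_k$ are constant;
\item the restriction of the period to $\Lambda(R)$ is constant.
\end{enumerate}
Take for $U'$ a neighborhood of $\psi$ in its orbit under the subtorus annihilating $\sigma^\perp$. Then (1) holds, and (4) gives $\Lambda(R)\subset\sigma^\perp\otimes\Q$. Using instead the subtorus annihilating $\Lambda(R)$ gives the opposite inclusion. Thus $\sigma^\perp\otimes\Q=\Lambda(R)\otimes\Q$, which is the first statement.

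If two invariants lie in the relative interior of one cone, so does the segment joining them, and $\Lambda(R)\otimes\Q$ is constant on it. Conversely, by local polyhedrality, the semifan cuts a rational segment in the positive cone into finitely many rational points and open intervals. If these do not all lie in the relative interior of one cone, then some interval has an endpoint in a proper face of its cone. The rank of $\Lambda(R)$ jumps at that endpoint.
\end{proof}

\begin{example}
Suppose that three rational curves pass through a toric component of the divisor model. Choose an edge of each at this vertex, with pairwise independent primitive directions $m_1,m_2,m_3$. Let $A_1,A_2,A_3$ be the half-curves lying beyond these edges. The proof of Lemma~\ref{lem:span} completes
$$\det(m_2,m_3)\,A_1+\det(m_3,m_1)\,A_2+\det(m_1,m_2)\,A_3$$
to a class in $\Lambda(R)\otimes\Q$. If this class is not a multiple of $L$, then $\lambda$ is not interior to a maximal cone, and its cone is orthogonal to this class.
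\end{example}

\begin{question}
For elliptic surfaces, the cones of the rational curve fan are labeled by Dynkin diagrams \cite{ABE22}. Is there a comparable list of the orbits of cones of $\mathfrak F^\rc$ for $d=1$, where the rational curves lie over the $324$ bitangents of a plane sextic?
\end{question}

\end{document}
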